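\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[headings]{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\prob}{\mathsf{P}}
\newcommand{\Ex}{\mathsf{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\go}{\omega}
\newcommand{\gth}{\vartheta}

\title[Analyticity and Griffiths singularities in pinning models]{Analyticity and Griffiths singularities\\ in the localized phase of pinning models}
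\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Giacomin, Legrand and Zamparo proved that the free energy of the pinning model is of class Gevrey-$3$ in the localized phase when the disorder is Gaussian with summable covariances. We prove that it is real analytic there, provided that the covariances do not sum to zero. This is new even for independent Gaussian charges, and it extends to long-range environments such as fractional Gaussian noise. Without the condition on the sum we obtain the class Gevrey-$2$, and we do the same for all i.i.d.\ charges with an exponential moment. For the latter the exponent $2$ is optimal: if the renewal has finite mean, then almost every binary disorder produces a Griffiths singularity inside the localized phase, as predicted by Kafri and Mukamel. The proofs combine an expansion of the free energy over intervals with complex deformations of the law of the disorder.

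\medskip
\noindent\emph{AMS subject classification (2020 MSC)}: 60K37, 82B44, 60K35, 30C15.
\end{abstract}
\maketitle

\section{Regularity in the localized phase}

\subsection{The model and its environment}

A pinning model describes a polymer that is rewarded or penalized each time it touches a defect line \cite{G07,Vel06}. When the mean reward exceeds a critical value, the contacts have a positive density and the polymer is called \emph{localized}. Without disorder the free energy is analytic in the whole localized phase. A disordered chain, however, may contain arbitrarily long stretches that look critical. Since the work of Griffiths \cite{Gri69} it is known that rare regions can destroy analyticity away from a phase transition. We study whether this happens for pinning, and we find that the answer depends on the law of the disorder.

We use the notation of \cite{GLZ}. Let $S=\{0,T_1,T_1+T_2,\ldots\}$ be a renewal process with law $\prob$, whose increments take values in $\N:=\{1,2,\ldots\}$ and satisfy
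\[
p(t):=\prob[T_1=t]=\frac{\ell(t)}{t^{1+\alpha}}>0\qquad\text{for all }t\in\N,
\]
with $\alpha\ge0$ and $\ell$ slowly varying. Let $X_a$ be the indicator of $\{a\in S\}$ and put $L_n:=\sum_{a=1}^nX_a$. Given $h\in\R$ and real \emph{charges} $\go=(\go_a)_{a\in\N_0}$, the partition function and the polymer measure are
\[
Z_{n,h}(\go):=\Ex\Big[\ee^{\sum_{a=1}^n(h+\go_a)X_a}X_n\Big],\qquad
\frac{\dd\prob_{n,h,\go}}{\dd\prob}:=\frac{\ee^{\sum_{a=1}^n(h+\go_a)X_a}X_n}{Z_{n,h}(\go)}.
\]
The charges are random with law $\bbP$, and $\gth$ denotes the shift $(\gth\go)_a:=\go_{a+1}$. We work throughout under the following hypothesis.

\begin{assumption}\label{ass}
We have $\go_a=\xi_a+\eta_a$, where $\xi$ and $\eta$ are independent sequences, either of which may vanish, such that:
\begin{enumerate}[label=(\roman*)]
\item $\xi$ is centered, stationary and Gaussian with covariance function $\gamma(a):=\bbE[\xi_0\xi_a]$, and for some $\kappa\in(0,1]$ the matrices $\Gamma_n:=(\gamma(|a-b|))_{1\le a,b\le n}$ have operator norm $\|\Gamma_n\|=O(n^{1-\kappa})$;
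\item $\eta$ is i.i.d.\ and $\bbE[\ee^{t|\eta_0|}]<\infty$ for some $t>0$.
\end{enumerate}
\end{assumption}

Since $\|\Gamma_n\|\le2\sum_{a<n}|\gamma(a)|$, the case $\kappa=1$ contains the Gaussian environments with summable covariances studied in \cite{GLZ}. It also contains the sub-exponential i.i.d.\ environments of \cite{GZ}. The case $\kappa<1$ allows non-summable covariances of order $a^{-\kappa}$.

Let $\nu$ be the spectral measure of $\xi$ on $(-\pi,\pi]$, so that $\gamma(|a|)=\int\ee^{\ii ak}\nu(\dd k)$. Testing $\Gamma_n$ on a plane wave gives $n\nu(\{k\})\le\|\Gamma_n\|$. Hence $\nu$ has no atoms and $\xi$ is ergodic \cite[\S14.2]{CFS82}. As $\eta$ is mixing, $\go$ is ergodic too. By the superadditive ergodic theorem (see \cite[Theorem~4.6]{G07}), the \emph{free energy}
\[
f(h):=\lim_{n\uparrow\infty}\frac1n\log Z_{n,h}(\go)=\lim_{n\uparrow\infty}\frac1n\bbE[\log Z_{n,h}]
\]
exists almost surely. It is convex, non-negative and non-decreasing. The \emph{localized phase} is the interval $(h_c,+\infty)$, where $h_c:=\inf\{h:f(h)>0\}\in[-\infty,+\infty)$.

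\subsection{Main results}

For Gaussian charges with summable covariances, Theorem~1.3 of \cite{GLZ} shows that $f$ is smooth and strictly convex in the localized phase, that the finite-volume derivatives converge, and that $|\partial_h^rf|\le c^r(r!)^3$. The same bound was obtained for i.i.d.\ charges in \cite{GZ}. Our first result replaces $(r!)^3$ by $r!$.

\begin{theorem}\label{thm:analytic}
Suppose that there are $c_o>0$ and $k_o\in(0,1]$ such that
\begin{equation}\label{eq:spec}
\nu(\dd k)\ge c_o\,k^{\kappa-1}\dd k\qquad\text{on }(0,k_o).
\end{equation}
Then $f$ is real analytic on $(h_c,+\infty)$. More precisely, for every $h_o>h_c$ there are $\delta,c>0$ such that $\partial_hf$ has a bounded holomorphic extension to $\{z\in\bbC:\Re z>h_o,\ |\Im z|<\delta\}$ and
\[
\sup_{h\ge h_o}|\partial_h^rf(h)|\le c^r\,r!\qquad\text{for all }r\in\N.
\]
\end{theorem}

If $\gamma$ is summable, then $\nu$ has a continuous density, and \eqref{eq:spec} with $\kappa=1$ is equivalent to
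\[
\sigma^2:=\gamma(0)+2\sum_{a\in\N}\gamma(a)>0.
\]
One always has $\sigma^2\ge0$. The condition $\sigma^2>0$ already appears in \cite[Theorem~1.5(iv)]{GLZ}, and it holds for every non-zero $\gamma\ge0$, in particular for i.i.d.\ Gaussian charges. An example with $\kappa<1$ is fractional Gaussian noise with Hurst index $1-\kappa/2\in(1/2,1)$.

The next result does not require \eqref{eq:spec}. For $\kappa=1$ it contains all the conclusions of \cite[Theorem~1.3]{GLZ}, with the exponent $3$ lowered to $2$.

\begin{theorem}\label{thm:gevrey}
The free energy is $\mathcal C^\infty$ on $(h_c,+\infty)$, and $v(h):=\partial_h^2f(h)>0$ there. For $\bbP$-a.e.\ $\go$, every compact $H\subset(h_c,+\infty)$ and every $r\in\N_0$,
\[
\lim_{n\uparrow\infty}\sup_{h\in H}\Big|\frac1n\partial_h^r\log Z_{n,h}(\go)-\partial_h^rf(h)\Big|
=\lim_{n\uparrow\infty}\sup_{h\in H}\Big|\frac1n\bbE[\partial_h^r\log Z_{n,h}]-\partial_h^rf(h)\Big|=0.
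\]
Moreover $f$ is of class Gevrey-$(1+1/\kappa)$: for every $h_o>h_c$ there is $c>0$ such that
\[
\sup_{h\ge h_o}|\partial_h^rf(h)|\le c^r(r!)^{1+1/\kappa}\qquad\text{for all }r\in\N.
\]
\end{theorem}

The proof also gives Gaussian tails for the contact number. The exponent in \cite[Theorem~1.4]{GLZ} is proportional to $u^2/(n+u^{5/3})$.

\begin{corollary}\label{cor}
For $\bbP$-a.e.\ $\go$:
\begin{enumerate}[label=(\roman*)]
\item for every $h_o>h_c$ there is $c_\go>0$ such that, for all $n\in\N$, $u\ge0$ and $h\ge h_o$,
\[
\prob_{n,h,\go}\big[|L_n-\Ex_{n,h,\go}[L_n]|>u\big]\le2\ee^{-c_\go u^2/n};
\]
\item under $\prob_{n,h,\go}$, the variable $(L_n-\Ex_{n,h,\go}[L_n])/\sqrt{nv(h)}$ converges to the standard normal law in Kolmogorov distance, uniformly for $h$ in compact subsets of $(h_c,+\infty)$.
\end{enumerate}
\end{corollary}

Finally, we show that analyticity can fail, and that the exponent $2$ in the case $\kappa=1$ of Theorem~\ref{thm:gevrey} cannot be lowered.

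\begin{theorem}\label{thm:griffiths}
Suppose that $\Ex[T_1]<\infty$, as is the case when $\alpha>1$. Let the charges be i.i.d.\ with $\bbP[\go_0=0]=\eps$ and $\bbP[\go_0=\beta]=1-\eps$, where $\beta>0$ and $\eps\in(0,1)$. Then $h_c<0$, and for Lebesgue-almost every $(\beta,\eps)$
\[
\limsup_{r\uparrow\infty}\frac{\log|\partial_h^rf(0)|}{r\log r}=2.
\]
For these parameters $f$ is not analytic at $0$, and near $0$ it lies in no Gevrey class of order less than $2$.
\end{theorem}

By Theorem~\ref{thm:analytic}, adding to these charges i.i.d.\ Gaussian noise of any positive variance makes $f$ analytic in the whole localized phase.

\subsection{Discussion of the results}

\noindent{\it Earlier work.}
For i.i.d.\ charges, smoothness of $f$ is due to Giacomin and Toninelli \cite{GT06}, and the Gevrey-$3$ bound to Giacomin and Zamparo \cite{GZ}. Giacomin, Legrand and Zamparo \cite{GLZ} extended both to summable Gaussian correlations. To our knowledge these are the best regularity results available. Non-summable correlations, for which $h_c$ may equal $-\infty$ \cite{Ber13}, are not treated in \cite{GLZ}.

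Kafri and Mukamel \cite{KM03} studied binary disorder in the limit $\beta\uparrow\infty$, where the chain breaks into independent homogeneous pieces. They argued that this reduced model has a Griffiths singularity and predicted that it survives at large finite $\beta$. Giacomin and Greenblatt \cite{GG} proved the singularity of the reduced model, with sharp asymptotics, for a particular renewal with $\alpha=1/2$. They also raised the question of analyticity for the full model (see also \cite[Remark~1.1]{GZ}). Theorems~\ref{thm:analytic} and~\ref{thm:griffiths} show that both answers occur.

\medskip
\noindent{\it Origin of the methods.}
We expand $\log Z_{n,h}$ by inclusion--exclusion over intervals, as in the finite lattice method \cite{dNE77}. The path exchange of Karlin and McGregor \cite{KMcG59} bounds each term by the probability that two replicas do not meet. The use of this probability comes from \cite{GT06,GZ}, and its exponential decay for summable covariances is \cite[Lemma~4.5]{GLZ}. We give a different proof of the decay, which also covers $\kappa<1$. It compares the contact set with independent Bernoulli variables, a familiar device for homogeneous pinning of interfaces \cite[\S5.3]{Vel06}.

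To prove analyticity we make the \emph{law} of the charges complex and keep the polymer weights real. This idea has been used for the density of states of the Anderson model \cite{CFS84} and for Lyapunov exponents \cite{Per91}. It needs no volume-independent zero-free region for $Z_{n,h}$. The proof of Theorem~\ref{thm:griffiths} starts from the reduced model of \cite{KM03,GG}. It uses an invariant complex cone, in the spirit of \cite{Rug10}, and a potential-theoretic argument of the kind used for convergence sets of formal power series \cite{LM88}.

\medskip
\noindent{\it What remains open.}
For Gaussian charges with summable covariances and $\sigma^2=0$ we prove Gevrey-$2$ regularity, but we do not know whether $f$ is analytic. Theorem~\ref{thm:griffiths} leaves out a null set of parameters, as well as renewals of infinite mean.

\subsubsection*{Organization of the paper}
Section~\ref{sec:env} contains the two estimates on the environment that we need. Section~\ref{sec:rep} introduces the expansion and bounds its terms. Theorems~\ref{thm:analytic} and~\ref{thm:gevrey} and Corollary~\ref{cor} are proved in Section~\ref{sec:reg}, and Theorem~\ref{thm:griffiths} in Section~\ref{sec:grif}. The constants $c$ and $C$ are positive and may change from one formula to the next.

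\section{Two estimates on the environment}\label{sec:env}

\subsection{An exponential moment bound}

The first estimate is standard concentration of measure.

\begin{proposition}\label{prop:conc}
There are $C_o,t_o>0$ with the following property. If $\Phi:\R^n\to\R$ satisfies $|\Phi(x)-\Phi(x')|\le\sum_a|x_a-x'_a|$, then the random variable $\Phi=\Phi(\go_1,\ldots,\go_n)$ satisfies
\[
\bbE\big[\ee^{t(\Phi-\bbE[\Phi])}\big]\le\ee^{C_ot^2n^{2-\kappa}}\qquad\text{for }0\le t\le t_o.
\]
\end{proposition}

\begin{proof}
Write $(\xi_1,\ldots,\xi_n)=\Gamma_n^{1/2}\zeta$ with $\zeta$ standard normal. For fixed $\eta$, the variable $\Phi$ is a Lipschitz function of $\zeta$ for the Euclidean norm, with constant $\sqrt{n\|\Gamma_n\|}$. Put $\Psi(\eta):=\bbE[\Phi\,|\,\eta]$. Gaussian concentration \cite[Theorem~5.5]{BLM} gives
\[
\bbE\big[\ee^{t(\Phi-\Psi)}\,\big|\,\eta\big]\le\ee^{t^2n\|\Gamma_n\|/2}.
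\]
The function $\Psi$ is $1$-Lipschitz in each coordinate. If $\psi:\R\to\R$ is $1$-Lipschitz and $t$ is small, Jensen's inequality and symmetry give
\[
\bbE\big[\ee^{t(\psi(\eta_0)-\bbE[\psi(\eta_0)])}\big]\le\bbE\big[\cosh\big(t(\psi(\eta_0)-\psi(\eta_1))\big)\big]\le\bbE\big[\cosh(t(\eta_0-\eta_1))\big]\le\ee^{Ct^2}.
\]
Applying this to the $n$ martingale increments of $\Psi$ yields $\bbE[\ee^{t(\Psi-\bbE[\Psi])}]\le\ee^{Ct^2n}$. The two bounds together prove the claim.
\end{proof}

\subsection{The cost of shifting the charges}

Let $\one:=(1,\ldots,1)^\top\in\R^n$. The quantity $Q_n$ below is the inverse variance of the best linear unbiased estimator of the mean of $\xi$. Its order of growth is classical \cite{Ade74}. We include a proof because our hypothesis concerns only a neighborhood of the zero frequency.

\begin{lemma}\label{lem:Q}
Under \eqref{eq:spec}, $\Gamma_n$ is invertible and $Q_n:=\one^\top\Gamma_n^{-1}\one\le C_1n^\kappa$, with $C_1$ independent of $n$.
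\end{lemma}

\begin{proof}
Take $x\in\R^n\setminus\{0\}$ and set $y:=\sin^2(k/2)/\sin^2(k_o/2)$. Then $\sum_{a=1}^nx_a\cos(ak)=P(y)$, where $P$ is a non-zero polynomial of degree at most $n$ with $P(0)=\one^\top x$. On $(0,k_o)$ we have $y\asymp k^2$ and $\dd y/\dd k\asymp k$. Therefore
\[
x^\top\Gamma_nx=\int\Big|\sum_{a=1}^nx_a\ee^{\ii ak}\Big|^2\nu(\dd k)\ge c\int_0^1P(y)^2y^{\kappa/2-1}\dd y>0.
\]
For distinct $\lambda_0,\ldots,\lambda_n>-1/2$, the squared distance in $L^2[0,1]$ from $y^{\lambda_0}$ to the span of $y^{\lambda_1},\ldots,y^{\lambda_n}$ is
\[
\frac1{2\lambda_0+1}\prod_{j=1}^n\Big(\frac{\lambda_j-\lambda_0}{\lambda_j+\lambda_0+1}\Big)^2,
\]
see \cite[\S4.2]{BE95}. With $\lambda_j:=j+\kappa/4-1/2$ we obtain
\[
\int_0^1P(y)^2y^{\kappa/2-1}\dd y\ge\frac{2P(0)^2}{\kappa}\prod_{j=1}^n\Big(1+\frac\kappa{2j}\Big)^{-2}\ge\frac{P(0)^2}{(\ee n)^\kappa}.
\]
Thus $(\one^\top x)^2\le C_1n^\kappa\,x^\top\Gamma_nx$. Now choose $x=\Gamma_n^{-1}\one$.
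\end{proof}

\section{Two replicas in the localized phase}\label{sec:rep}

\subsection{An expansion over intervals}

For integers $0\le a\le b$, let $\cT_{a,b}$ be the family of sets of integers $\tau=\{a=t_0<\cdots<t_l=b\}$. Define
\[
p(\tau):=\prod_{i=1}^lp(t_i-t_{i-1}),\qquad W(\tau):=p(\tau)\prod_{c\in\tau}\ee^{h+\go_c},\qquad Y_{a,b}:=\sum_{\tau\in\cT_{a,b}}W(\tau).
\]
Both endpoints carry a weight, so $Y_{a,b}=\ee^{h+\go_a}Z_{b-a,h}(\gth^a\go)$, with $Z_{0,h}:=1$. We equip $\cT_{a,b}$ with the probability $W/Y_{a,b}$. On $\cT_{0,n}$ this is the law of $S\cap[0,n]$ under $\prob_{n,h,\go}$.

For $m\ge2$ put
\[
D_m(h,\go):=\log\frac{Y_{0,m}\,Y_{1,m-1}}{Y_{0,m-1}\,Y_{1,m}}\qquad\text{and}\qquad G_m:=\partial_hD_m.
\]
These are functions of $h+\go_1,\ldots,h+\go_{m-1}$ only. For $b\in\N$, a telescopic sum gives
\[
\sum_{a=0}^{b-2}D_{b-a}(h,\gth^a\go)=\log\frac{Y_{0,b}}{Y_{0,b-1}}-\log\frac{Y_{b-1,b}}{Y_{b-1,b-1}}=\log\frac{Z_{b,h}(\go)}{Z_{b-1,h}(\go)}-\log p(1)-h-\go_b.
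\]
Summing over $b\le n$ and differentiating, we get
\begin{equation}\label{eq:expansion}
\partial_h\log Z_{n,h}(\go)=n+\sum_{m=2}^n\sum_{a=0}^{n-m}G_m(h,\gth^a\go).
\end{equation}

Let $\prob_A$ and $\prob_B$ be the product probabilities on $\cT_{0,m}\times\cT_{1,m-1}$ and on $\cT_{0,m-1}\times\cT_{1,m}$, respectively. Define
\[
q_m(h,\go):=\max\big\{\prob_A[\tau\cap\tau'=\emptyset],\ \prob_B[\tau\cap\tau'=\emptyset]\big\}\in(0,1].
\]

\begin{lemma}\label{lem:swap}
For all $m\ge2$ and all $\go$, the function $G_m(\cdot,\go)$ extends holomorphically to the strip $|\Im z|\le1/(2m)$, where
\[
|G_m(z,\go)|\le24\,m\,q_m(\Re z,\go).
\]
\end{lemma}

\begin{proof}
Write $z=h+\ii y$ and $q:=q_m(h,\go)$. If $(\tau,\tau')\in\cT_{0,m}\times\cT_{1,m-1}$ has a first common point $c$, exchange the parts of the two sets that follow $c$:
\begin{equation}\label{eq:swap}
(\tau,\tau')\mapsto\Big((\tau\cap[0,c])\cup(\tau'\cap[c,m]),\ (\tau'\cap[0,c])\cup(\tau\cap[c,m])\Big).
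\end{equation}
The first common point is unchanged, so this is a bijection onto the intersecting pairs in $\cT_{0,m-1}\times\cT_{1,m}$. It preserves $W(\tau)W(\tau')$ and $N:=|\tau|+|\tau'|\le2m$. Hence, conditionally on intersection, $N$ has the same law under $\prob_A$ and $\prob_B$. It follows that $|\Ex_A[\phi(N)]-\Ex_B[\phi(N)]|\le2q\max_{0\le j\le2m}|\phi(j)|$ for every function $\phi$.

The extension of $G_m$ is
\[
G_m(z,\go)=\frac{\Ex_A[N\ee^{\ii yN}]}{\Ex_A[\ee^{\ii yN}]}-\frac{\Ex_B[N\ee^{\ii yN}]}{\Ex_B[\ee^{\ii yN}]}.
\]
Since $|y|N\le1$, both denominators have real part at least $\cos1>1/2$, and they differ by at most $2q$. The numerators are bounded by $2m$ and differ by at most $4mq$. Thus $|G_m(z,\go)|\le8mq+16mq$.
\end{proof}

\subsection{The probability of no common contact}

By \cite[Theorem~1.5.3]{BGT} we have $\sup_{t'\ge t}p(t')\sim p(t)$ as $t\uparrow\infty$, so $K:=\sup_{t\le t'}p(t')/p(t)$ is finite. Put $Z^-_{t,h}(\go):=\ee^{-h-\go_t}Z_{t,h}(\go)$ and
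\[
\pi(h,\go):=\bigg(1+K\ee^{-h-\go_0}\sum_{t\in\N}\frac1{Z^-_{t,h}(\go)}\bigg)^{-1}\in[0,1].
\]
This function is non-decreasing in $h$. If $h>h_c$, then $t^{-1}\log Z^-_{t,h}\to f(h)>0$ almost surely, and so $\pi(h,\cdot)>0$ almost surely.

\begin{lemma}\label{lem:dom}
Let $a<c<b$ and let $\tau$ be sampled from $\cT_{a,b}$. Given $\tau\cap[a,c-1]$, the conditional probability that $c\in\tau$ is at least $\pi(h,\gth^c\go)$.
\end{lemma}

\begin{proof}
Let $i$ be the last point of $\tau\cap[a,c-1]$. The next point of $\tau$ equals $j\in\{c,\ldots,b\}$ with conditional probability proportional to $p(j-i)Y_{j,b}$. For $j>c$, keeping in $Y_{c,b}$ only the sets that contain $j$ gives
\[
Y_{c,b}\ge\ee^{h+\go_c}Z^-_{j-c,h}(\gth^c\go)\,Y_{j,b}.
\]
Hence the conditional odds against $c\in\tau$ are
\[
\sum_{j=c+1}^b\frac{p(j-i)Y_{j,b}}{p(c-i)Y_{c,b}}\le K\ee^{-h-\go_c}\sum_{t\in\N}\frac1{Z^-_{t,h}(\gth^c\go)}.\qedhere
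\]
\end{proof}

\begin{proposition}\label{prop:decay}
For every $h_o>h_c$ there are $C,\lambda>0$ such that for all $m\ge2$
\[
\bbE\Big[\sup_{h\ge h_o}q_m(h,\cdot)\Big]\le C\ee^{-\lambda m^\kappa}.
\]
\end{proposition}

\begin{proof}
We may assume that $m\ge6$. Set $\Phi:=\frac12\sup_{h\ge h_o}\log q_m(h,\cdot)\le0$, which is a function of $\go_1,\ldots,\go_{m-1}$.

Under $\prob_A$ or $\prob_B$, reveal the two independent sets from left to right. By Lemma~\ref{lem:dom}, for $h\ge h_o$ each site $c\in\{2,\ldots,m-2\}$ belongs to both sets with conditional probability at least $\pi(h_o,\gth^c\go)^2$. Therefore $2\Phi\le-\sum_{c=2}^{m-2}\pi(h_o,\gth^c\go)^2$, and
\[
\bbE[\Phi]\le-\chi m\qquad\text{with}\qquad\chi:=\tfrac14\bbE\big[\pi(h_o,\cdot)^2\big]>0.
\]

Adding $x$ to one charge multiplies every weight $W(\tau)W(\tau')$ by a number between $1$ and $\ee^{2x}$. It thus changes $\log q_m$ by at most $2|x|$, for every $h$. So Proposition~\ref{prop:conc} applies to $\Phi$. Choose $t:=t_1m^{\kappa-1}$ with $t_1:=\min\{2,t_o,\chi/(2C_o)\}$. Since $\Phi\le0$ and $t\le2$,
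\[
\bbE[\ee^{2\Phi}]\le\bbE[\ee^{t\Phi}]\le\ee^{-t\chi m+C_ot^2m^{2-\kappa}}\le\ee^{-t_1\chi m^\kappa/2}.\qedhere
\]
\end{proof}

\section{Regularity, analyticity and quenched fluctuations}\label{sec:reg}

\subsection{Gevrey regularity}

\begin{proof}[Proof of Theorem~\ref{thm:gevrey}]
Fix $h_o>h_c$ and $\delta\in(0,1/2]$ with $h_o-\delta>h_c$. By Lemma~\ref{lem:swap} and Cauchy's estimate on discs of radius $\delta/m$, for $r\in\N_0$
\begin{equation}\label{eq:B}
\sup_{h\ge h_o}|\partial_h^rG_m(h,\go)|\le B_{m,r}(\go):=24\,r!\,\delta^{-r}m^{r+1}\sup_{h\ge h_o-\delta}q_m(h,\go).
\end{equation}
Let $\lambda$ be given by Proposition~\ref{prop:decay} at $h_o-\delta$. The inequality $x^r\le r!\,\ee^x$ with $x=\kappa\lambda m^\kappa/2$ yields $m^r\le C^r(r!)^{1/\kappa}\ee^{\lambda m^\kappa/2}$. Hence
\begin{equation}\label{eq:sumB}
\sum_{m\ge2}\bbE[B_{m,r}]\le C^{r+1}(r!)^{1+1/\kappa}.
\end{equation}
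Thus $\rho(h):=1+\sum_{m\ge2}\bbE[G_m(h,\cdot)]$ is smooth on $(h_c,+\infty)$ and can be differentiated term by term. By \eqref{eq:expansion},
\[
\frac1n\bbE[\partial_h\log Z_{n,h}]=1+\sum_{m=2}^n\frac{n-m+1}n\,\bbE[G_m(h,\cdot)].
\]
This converges to $\rho$, with all its derivatives, uniformly on $[h_o,+\infty)$. Integrating in $h$ shows that $\rho=\partial_hf$, that is,
\begin{equation}\label{eq:series}
\partial_hf(h)=1+\sum_{m\ge2}\bbE[G_m(h,\cdot)]\qquad\text{for }h>h_c.
\end{equation}
We have proved smoothness and the convergence of the expectations for $r\ge1$. The Gevrey bound follows from \eqref{eq:sumB}.

We turn to the almost sure convergence. Fix $m$ and $r$. Birkhoff's theorem shows that, almost surely,
\[
\lim_{n\uparrow\infty}\frac1n\sum_{a=0}^{n-m}\partial_h^rG_m(h,\gth^a\go)=\bbE[\partial_h^rG_m(h,\cdot)]
\]
for all rational $h\ge h_o$. These averages are equi-Lipschitz in $h$, by \eqref{eq:B} and $q_m\le1$, so the convergence is uniform on compact subsets of $[h_o,+\infty)$. Uniformly in $h\ge h_o$, the terms with $m>M$ add up to at most
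\[
\frac1n\sum_{a=0}^{n-1}\sum_{m>M}B_{m,r}(\gth^a\go).
\]
This tends almost surely to $\sum_{m>M}\bbE[B_{m,r}]$, which vanishes as $M\uparrow\infty$. Together with \eqref{eq:expansion}, and letting $h_o\downarrow h_c$ along a sequence, we get the claim for all derivatives of positive order. For $r=0$, both statements follow from the definition of $f$, because $h\mapsto n^{-1}\log Z_{n,h}$ is $1$-Lipschitz.

It remains to show that $v(h)>0$. Recall that $\partial_h^2\log Z_{n,h}$ is the variance of $L_n$ under $\prob_{n,h,\go}$. Condition on the variables $X_a$ with $a$ even. If $a$ is odd and $X_{a-1}=X_{a+1}=1$, then $X_a$ is conditionally independent of all the other variables, and its conditional variance is
\[
V_a:=\frac{p(1)^2p(2)\,\ee^{h+\go_a}}{(p(1)^2\ee^{h+\go_a}+p(2))^2}>0.
\]
The law of total variance and Lemma~\ref{lem:dom} then give
\[
\partial_h^2\log Z_{n,h}(\go)\ge\sum_{3\le a\le n-2,\ a\text{ odd}}\pi(h,\gth^{a-1}\go)\,V_a\,\pi(h,\gth^{a+1}\go).
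\]
All the summands have the same positive expectation. Taking expectations, dividing by $n$ and letting $n\uparrow\infty$ completes the proof.
\end{proof}

\subsection{Analyticity}

For a fixed environment, the $m$-th term of the expansion is controlled only in a strip of width of order $1/m$. Its Gaussian average, however, is entire.

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Write $G_m(h,\go)=\Psi_m(h+\go_1,\ldots,h+\go_{m-1})$. By Lemma~\ref{lem:swap}, the function $\Psi_m$ is bounded on $\R^{m-1}$. By Lemma~\ref{lem:Q}, the vector $(\xi_1,\ldots,\xi_{m-1})$ has the density
\[
\phi_m(x):=\det(2\pi\Gamma_{m-1})^{-1/2}\exp\big(-\tfrac12x^\top\Gamma_{m-1}^{-1}x\big),
\]
which we extend to $x\in\bbC^{m-1}$ by the same formula. For $z\in\bbC$ define
\[
g_m(z):=\int_{\R^{m-1}}\bbE\big[\Psi_m(x_1+\eta_1,\ldots,x_{m-1}+\eta_{m-1})\big]\,\phi_m(x-z\one)\,\dd x.
\]
The function $g_m$ is entire, and $g_m(h)=\bbE[G_m(h,\cdot)]$ for real $h$. For real $x$, $h$ and $y$ we have
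\[
\big|\phi_m\big(x-(h+\ii y)\one\big)\big|=\ee^{y^2Q_{m-1}/2}\,\phi_m(x-h\one).
\]
Fix $h_o>h_c$. Lemmas~\ref{lem:Q} and~\ref{lem:swap} and Proposition~\ref{prop:decay} give, for $h\ge h_o$,
\[
|g_m(h+\ii y)|\le\ee^{y^2Q_{m-1}/2}\,\bbE\big[|G_m(h,\cdot)|\big]\le Cm\,\ee^{-(\lambda-C_1y^2/2)m^\kappa}.
\]
Hence $1+\sum_{m\ge2}g_m(z)$ converges uniformly to a bounded holomorphic function on the half-strip $\{\Re z>h_o,\ |\Im z|<\sqrt{\lambda/C_1}\}$. By \eqref{eq:series}, this function extends $\partial_hf$. To bound the derivatives on $[h_o,+\infty)$, apply this conclusion at a point of $(h_c,h_o)$ and use Cauchy's estimate.
\end{proof}

\subsection{Concentration and CLT for the contact number}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Taylor's formula, for every $t\in\R$ there is $h'$ between $h$ and $h+t$ such that
\begin{equation}\label{eq:mgf}
\log\Ex_{n,h,\go}\big[\ee^{t(L_n-\Ex_{n,h,\go}[L_n])}\big]=\frac{t^2}2\,\partial_h^2\log Z_{n,h'}(\go).
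\end{equation}
Choose $\delta>0$ such that $h_o-\delta$ is rational and larger than $h_c$. By \eqref{eq:expansion}, \eqref{eq:B}, \eqref{eq:sumB} and Birkhoff's theorem, almost surely there is $C_\go\ge1/\delta$ such that $\partial_h^2\log Z_{n,h'}(\go)\le C_\go n$ for all $n$ and all $h'\ge h_o-\delta$. For $u\le n$, the Chernoff bound with $t=\pm u/(C_\go n)$ proves (i) with $c_\go=1/(2C_\go)$. For $u>n$ the event in (i) is empty.

For (ii), let $h_n\to h>h_c$, and use \eqref{eq:mgf} at $h_n$ with $t=x/\sqrt{nv(h_n)}$. By Theorem~\ref{thm:gevrey}, the right-hand side tends to $x^2/2$ for every $x\in\R$. This gives convergence in law, and hence in Kolmogorov distance. Since the sequence $(h_n)$ is arbitrary, the convergence is uniform on compact sets.
\end{proof}

\section{The Griffiths singularity for binary disorder}\label{sec:grif}

In this section $\Ex[T_1]<\infty$ and the charges are as in Theorem~\ref{thm:griffiths}. Denote the partition function of the pure model by
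\[
U_n(z):=\Ex[\ee^{zL_n}X_n],\qquad z\in\bbC.
\]
The renewal theorem and $U_n(0)\ge p(n)>0$ imply $u:=\inf_nU_n(0)>0$. Together with the law of large numbers for $L_n$, this gives $c_1\in(0,1)$ such that $\Ex[L_n\,|\,X_n=1]\ge c_1n$ for all large $n$. By Jensen's inequality, for such $n$
\begin{equation}\label{eq:jensen}
U_n(x)\ge U_n(0)\,\ee^{c_1nx}\qquad\text{for }x\ge0.
\end{equation}
Since $\log Z_{n,h}$ is convex in $\go$, we have $\bbE[\log Z_{n,h}]\ge\log U_n(h+\beta(1-\eps))$. Therefore $h_c\le-\beta(1-\eps)<0$.

We will show that the derivatives of $f$ at $h=0$ depend holomorphically on the parameters, up to and including $\beta=\infty$. A bound better than Gevrey-$2$ on a set of positive measure would then propagate to $\beta=\infty$, where we can disprove it.

\subsection{Complex parameters}

Let $I:=\{c\in\N:\go_c=\beta\}$ and $s:=1/(\ee^\beta-1)$, so that $\ee^{\beta X}=(s+X)/s$ for $X\in\{0,1\}$. For an arbitrary set $I\subseteq\N$ and $z,s\in\bbC$, define
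\[
\widehat Y_{a,b}(z,s):=\sum_{\tau\in\cT_{a,b}}p(\tau)\,\ee^{z(|\tau|-1)}\prod_{c\in I\cap(a,b)}\big(s+1_{\{c\in\tau\}}\big).
\]
When $s=1/(\ee^\beta-1)$, the quantities $Y_{a,b}$ and $\ee^h\widehat Y_{a,b}(h,s)$ differ by a factor that does not depend on $h$. The value $s=0$ corresponds to $\beta=\infty$.

\begin{lemma}\label{lem:zerofree}
For every $s_o>0$ there are $\delta\in(0,1)$ and $C>0$ such that, for all $I$, all $m\in\N$ and all $a,b$ with $0\le b-a\le m$, the function $\widehat Y_{a,b}$ has a holomorphic logarithm bounded by $Cm$ on
\[
\big\{(z,s)\in\bbC^2:|z|<\delta/m,\ \operatorname{dist}(s,[0,s_o])<2\delta\big\}.
\]
\end{lemma}

\begin{proof}
Let $\Sigma:=\{w\in\bbC:u/2\le|w|\le2/u,\ |\arg w|\le\pi/4\}$. Suppose that $w$, $w'$ and $w/w'$ belong to $\Sigma$, that $s\in[0,s_o]$, and that $x,x'\in[u,1]$. We claim that $(sw+x)/(sw'+x')$ lies in the interior of $\Sigma$. For the modulus,
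\[
|sw+x|\le\frac2u\Big(s|w'|+\frac u2\Big)<\frac2u\Big(s|w'|+u\cos\frac\pi4\Big)\le\frac2u|sw'+x'|,
\]
and the lower bound follows by symmetry. The argument of the ratio equals $\theta\arg w-\theta'\arg w'$ for some $\theta,\theta'\in[0,1)$. If $\arg w$ and $\arg w'$ have the same sign, its absolute value is at most $\max\{\theta,\theta'\}\pi/4$. Otherwise it is at most $\max\{\theta,\theta'\}|\arg(w/w')|$. This proves the claim.

By compactness, there is $\delta\in(0,1)$ such that
\begin{equation}\label{eq:cone}
\Re(sw+x)\ge\frac u2\qquad\text{and}\qquad\frac{sw+x}{sw'+x'}\in\Sigma
\end{equation}
whenever $w,w',w/w'\in\Sigma$, the complex number $s$ is within $2\delta$ of $[0,s_o]$, and the complex numbers $x,x'$ are within $2\delta$ of $[u,1]$.

Since $\widehat Y_{a,a}=1$, we may assume that $a<b$. Let $a=a_0<a_1<\cdots<a_{k+1}=b$, where $a_1,\ldots,a_k$ are the points of $I\cap(a,b)$. For $i<j$ set $U_{ij}:=U_{a_j-a_i}(z)$. If $|z|<\delta/m$, each $U_{ij}$ is within $\ee^\delta-1<2\delta$ of $[u,1]$. Expanding the product in the definition of $\widehat Y_{a,b}$ and using the renewal property, we find
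\[
\widehat Y_{a,b}(z,s)=\sum_{l\ge1}\ \sum_{0=i_0<\cdots<i_l=k+1}s^{k+1-l}\,U_{i_0i_1}\cdots U_{i_{l-1}i_l}.
\]
Hence $\widehat Y_{a,b}=y_0(0)$, where the numbers $y_j(i)$, $0\le i\le j\le k$, are defined by
\[
y_k(i):=U_{i,k+1},\qquad y_{j-1}(i):=s\,y_j(i)+U_{ij}\,y_j(j).
\]
The two terms of the recursion correspond to omitting and to selecting the index $j$.

By backward induction on $j$, the $y_j(i)$ are non-zero and all the ratios $y_j(i)/y_j(i')$ lie in $\Sigma$. For $j=k$ this is \eqref{eq:cone} with $s$ replaced by $0$. The inductive step is \eqref{eq:cone} with $w=y_j(i)/y_j(j)$, $w'=y_j(i')/y_j(j)$, $x=U_{ij}$ and $x'=U_{i'j}$. In particular,
\[
\widehat Y_{a,b}=y_k(k)\prod_{j=1}^k\frac{y_{j-1}(j-1)}{y_j(j)}
\]
is a product of $k+1\le m$ holomorphic factors, which are uniformly bounded and have real part at least $u/2$. The sum of their principal logarithms is the required function.
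\end{proof}

\begin{lemma}\label{lem:F}
Let $s_o>0$ and $\eps_o\in(0,1)$. There are bounded convex open sets $\cU\supset[0,s_o]$ and $\cV\supset[0,\eps_o]$ in $\bbC$, a constant $C$, and holomorphic functions $F_r$ on $\cU\times\cV$, $r\ge2$, such that:
\begin{enumerate}[label=(\roman*)]
\item $|F_r|\le C^r(r!)^2$;
\item for $s\in(0,s_o]$ and $\eps\in(0,\eps_o]$, one has $F_r(s,\eps)=\partial_h^rf(0)$ for the model with parameters $\beta=\log(1+1/s)$ and $\eps$;
\item $\cV$ is contained in the unit disc, and $F_r(0,\eps)=(1-\eps)^2\sum_{n\in\N}\eps^{n-1}\partial_z^r\log U_n(0)$ for $\eps\in\cV$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m\ge2$ and $I\subseteq\{1,\ldots,m-1\}$, put $\widehat A:=\widehat Y_{0,m}\widehat Y_{1,m-1}$, $\widehat B:=\widehat Y_{0,m-1}\widehat Y_{1,m}$ and
\[
d^{\,I}_{m,r}(s):=\partial_z^r\log(\widehat A/\widehat B)\big|_{z=0}.
\]
Take $\delta$ from Lemma~\ref{lem:zerofree}. Let $\cU$ and $\cU'$ be the neighborhoods of $[0,s_o]$ of radii $\delta$ and $2\delta$. By Cauchy's estimate, $|d^{\,I}_{m,r}|\le Cm\,r!\,(m/\delta)^r$ on $\cU'$.

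We claim that $d^{\,I}_{m,r}$ vanishes at $s=0$ to order at least $k:=|I\cap[2,m-2]|$. We may assume that $m\ge4$. The exchange \eqref{eq:swap} preserves the weights that define $\widehat A$ and $\widehat B$. Indeed, the factor of a site in $[2,m-2]$ depends only on how many of the two sets contain it. The factors of the sites $1$ and $m-1$ come from the set that starts at $0$ and from the set that ends at $m$, respectively, and they are unchanged too. So only disjoint pairs contribute to $\widehat A-\widehat B$. In a disjoint pair, every site of $I\cap[2,m-2]$ is missed by one of the two sets. Thus $\widehat A-\widehat B$ is divisible by $s^k$, and the claim follows from
\[
\partial_z\log(\widehat A/\widehat B)=(\widehat B/\widehat A)\,\partial_z\big[(\widehat A-\widehat B)/\widehat B\big].
\]

Let $\varphi$ map $\cU'$ conformally onto the unit disc with $\varphi(0)=0$, and let $\varrho:=\sup_{\cU}|\varphi|<1$. Schwarz's lemma and $k\ge|I|-2$ give
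\[
|d^{\,I}_{m,r}(s)|\le Cm\,r!\,(m/\delta)^r\varrho^{|I|-2}\qquad\text{for }s\in\cU.
\]
Choose $\varrho_1<1$ larger than $\eps_o+\varrho(1-\eps_o)$, and set $\cV:=\{\eps\in\bbC:|\eps|+\varrho|1-\eps|<\varrho_1\}$. Define
\[
F_r(s,\eps):=\sum_{m\ge2}\ \sum_{I\subseteq\{1,\ldots,m-1\}}\eps^{m-1-|I|}(1-\eps)^{|I|}\,d^{\,I}_{m,r}(s).
\]
By the binomial theorem, on $\cU\times\cV$ the $m$-th term is bounded by $Cm\,r!\,(m/\delta)^r\varrho_1^{m-1}$. Hence $F_r$ is holomorphic and satisfies (i). For the parameters in (ii), the $m$-th term equals $\bbE[\partial_h^{r-1}G_m(0,\cdot)]$. Since $h_c<0$, (ii) follows by differentiating \eqref{eq:series}.

For (iii), first take $\eps\in(0,\eps_o]$. For $s>0$, identity \eqref{eq:expansion} reads
\[
\partial_z^r\log\widehat Y_{0,n}(0,s)=\sum_{m=2}^n\sum_{a=0}^{n-m}d^{\,(I-a)\cap[1,m-1]}_{m,r}(s),
\]
and by continuity it also holds at $s=0$. Averaging over $I$ gives
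\[
F_r(0,\eps)=\lim_{n\uparrow\infty}\frac1n\bbE\big[\partial_z^r\log\widehat Y_{0,n}(0,0)\big].
\]
Now $\widehat Y_{0,n}(z,0)$ is the product of the $U_t(z)$ over the lengths $t$ of the intervals into which $I$ cuts $[0,n]$. The mean number of intervals of length $t$ is at most $n\eps^{t-1}$, and it is asymptotic to $n(1-\eps)^2\eps^{t-1}$. Moreover $\partial_z^r\log U_t(0)$ grows at most polynomially in $t$, by Lemma~\ref{lem:zerofree} with $I=\emptyset$. Dominated convergence proves (iii) for $\eps\in(0,\eps_o]$, and the identity theorem extends it to $\cV$.
\end{proof}

\subsection{Cumulants of the pure model}

We use Tur\'an's second main theorem \cite[Chapter~5]{Mon94}: for all $w_1,\ldots,w_N\in\bbC$ and $M\in\N_0$ there is an integer $r\in[M+1,M+N]$ such that
\begin{equation}\label{eq:turan}
\Big|\sum_{j=1}^Nw_j^r\Big|\ge\Big(\frac N{8\ee(M+N)}\Big)^N\max_j|w_j|^r.
\end{equation}

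\begin{lemma}\label{lem:pure}
There are no $g<2$ and $C>0$ such that $|\partial_z^r\log U_n(0)|\le C^nr^{gr}$ for all large $n$ and all $r\ge n$.
\end{lemma}

\begin{proof}
The function $\ee^{-z}U_n(z)$ is a polynomial of degree $n-1$ in $\ee^z$ with constant term $p(n)\ne0$. Hence
\[
U_n(z)=p(1)^n\,\ee^z\prod_{j=1}^{n-1}(\ee^z-\ee^{\zeta_j})\qquad\text{with }|\Im\zeta_j|\le\pi.
\]
Let $R_n:=\min_j|\zeta_j|>0$. We first show that
\begin{equation}\label{eq:R}
R_n=O\Big(\frac{\log n}n\Big).
\end{equation}
On the disc $|z|<R_n$, the function $\log(U_n(z)/U_n(0))=\sum_{r\ge1}b_rz^r$ is holomorphic and has real part at most $nR_n$. Carath\'eodory's inequality gives $|b_r|\le2nR_n^{1-r}$. Therefore, for $0<x\le R_n/2$,
\[
\log\frac{U_n(x)}{U_n(0)}+\log\frac{U_n(-x)}{U_n(0)}=2\sum_{j\ge1}b_{2j}x^{2j}\le\frac{6nx^2}{R_n}.
\]
By \eqref{eq:jensen}, $U_n(-x)\ge\ee^{-x}p(n)$ and $U_n(0)\le1$, the left-hand side is at least $(c_1n-1)x+\log p(n)$. The choice $x=c_1R_n/12$ gives $(c_1n/2-1)x\le-\log p(n)=O(\log n)$, which is \eqref{eq:R}.

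Suppose now that the bound in the statement holds. We may take $g\in(1,2)$. The partial fraction expansion $\partial_z^2\log(\ee^z-\ee^\zeta)=-\sum_{l\in\mathbb Z}(z-\zeta-2\pi\ii l)^{-2}$ implies, for $r\ge2$,
\[
\partial_z^r\log U_n(0)=-(r-1)!\sum_{j=1}^{n-1}\sum_{l\in\mathbb Z}(\zeta_j+2\pi\ii l)^{-r}.
\]
Since $|\zeta_j+2\pi\ii l|\ge\pi|l|$, the terms with $l\ne0$ contribute at most $n$ to the double sum. For large $n$ and $n\le r\le2n$ we deduce
\[
\Big|\sum_{j=1}^{n-1}\zeta_j^{-r}\Big|\le n+\frac{C^nr^{gr}}{(r-1)!}\le(C'n^{g-1})^r,
\]
with $C'$ independent of $n$ and $r$. By \eqref{eq:turan} with $M=N=n-1$, the left-hand side is at least $(16\ee R_n)^{-r}$ for one of these $r$. Thus $R_n\ge cn^{1-g}$, which contradicts \eqref{eq:R} because $g<2$.
\end{proof}

\subsection{From infinite to finite charges}

We recall the two-constants theorem. Let $\mathcal D\subset\bbC$ be a bounded domain, let $E\subset\mathcal D\cap\R$ be a compact set of positive length, and let $\mathcal K\subset\mathcal D$ be compact. Then there is $\theta\in(0,1)$ such that every bounded holomorphic function $F$ on $\mathcal D$ satisfies
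\begin{equation}\label{eq:two}
\sup_{\mathcal K}|F|\le\Big(\sup_E|F|\Big)^\theta\Big(\sup_{\mathcal D}|F|\Big)^{1-\theta}.
\end{equation}
Here one uses that a set of positive length is not polar; see \cite[\S4.3 and \S5.3]{Ran95}.

\begin{proof}[Proof of Theorem~\ref{thm:griffiths}]
We have already seen that $h_c<0$. Theorem~\ref{thm:gevrey} with $\kappa=1$ shows that the upper limit in the statement is at most $2$.

Call a sequence of functions $(H_r)$ \emph{small} on a set if, for some $g<2$ and all large $r$, we have $|H_r|\le r^{gr}$ on that set. Let the $H_r$ be holomorphic on a bounded domain $\mathcal D$ with $|H_r|\le C^r(r!)^2$, and let $J\subset\mathcal D$ be a compact real interval. We claim:
\begin{quote}
if $(H_r)$ is small at each point of a subset of $J$ of positive measure, then it is small on every compact subset of $\mathcal D$.
\end{quote}
Indeed, one of the compact sets $E_j:=\{x\in J:|H_r(x)|\le r^{(2-1/j)r}\text{ for all }r\ge j\}$ has positive measure. Then \eqref{eq:two} gives $\sup_{\mathcal K}|H_r|\le r^{(2-\theta/j+o(1))r}$, which proves the claim.

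Suppose that the theorem fails. By Lemma~\ref{lem:F}(ii), there are $s_o$ and $\eps_o$ such that $(F_r)$ is small at each point of a Borel subset of $(0,s_o]\times(0,\eps_o]$ of positive measure. By Fubini's theorem and the claim in the variable $s$, the sequence is small at $(0,\eps)$ for all $\eps$ in a subset of $(0,\eps_o]$ of positive measure. By the claim in the variable $\eps$, the sequence $(F_r(0,\cdot))$ is then small on a closed disc $\{|\eps|\le\eps_1\}\subset\cV$ with $\eps_1>0$.

Cauchy's estimate for the power series in Lemma~\ref{lem:F}(iii) now gives $g<2$ such that
\[
|\partial_z^r\log U_n(0)|\le(1-\eps_1)^{-2}\,\eps_1^{1-n}\,r^{gr}
\]
for all large $r$ and all $n\in\N$. This contradicts Lemma~\ref{lem:pure}.
\end{proof}

\end{document}
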